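\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\esp}{\operatorname{\mathbb{E}}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{model}{Model}

\title[Invertibility of inhomogeneous matrices]{On the invertibility of inhomogeneous random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a structural universality principle for the invertibility of random matrices with independent entries. Take any $n\times n$ pattern with $d$ positions in each row and column, and fill it with iid copies of a non-constant variable that has no atom at zero. We show that the resulting matrix is singular with probability at most $n\exp(-d^c)$, for an absolute constant $c>0$ and large $d$. No expansion, geometric structure or moment condition is required, and the result extends to all doubly stochastic variance profiles. In particular, a random signing of \emph{any} regular bipartite graph of degree at least $\log^C n$ is invertible with high probability. This is optimal up to the value of $C$. For centered entries with an atom at zero, the threshold moves to $\sqrt n$, up to logarithmic factors.
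\end{abstract}

\section{Introduction}

Given an $n\times n$ random matrix with discrete entries, a basic problem is to decide whether it is invertible with high probability. For iid signs this was proved by Koml\'os \cite{Kom}. Kahn, Koml\'os and Szemer\'edi \cite{KKS} showed that the singularity probability is exponentially small, and after the improvements \cite{TV,BVW} the optimal rate was found by Tikhomirov \cite{Tik}. Sparse matrices whose support is itself random have also been studied in depth; see \cite{BR,Cook17,Huang}, and \cite{LSYY} for recent work on signed random regular digraphs. Much less is known when the zeros are placed deterministically. This is the setting of the present paper.

\begin{model}
Let $W_n$ be an $n\times n$ matrix with iid entries distributed as a centered variable $\xi$ of unit variance. Let $\Sigma_n=(\sigma_{ij})$ be a non-random matrix such that $(\sigma_{ij}^2)$ is doubly stochastic. We study the entry-wise product $X_n=\Sigma_n\circ W_n$, and measure its sparsity by $\sigma_n^*=\max_{i,j}|\sigma_{ij}|$.
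\end{model}

The main example is $\Sigma_n=d^{-1/2}A$, where $A$ is a $0/1$ matrix with $d$ ones in each row and column. For the symmetric version of the model, Altschuler, Santos, Tikhomirov and Youssef \cite{ASTY} established a \emph{structural universality} principle at the edge of the spectrum. If $\xi$ is sub-Gaussian and $\sigma_n^*\sqrt{\log n}\to0$, there are no outliers, whatever the profile. The matrix
$\left(\begin{smallmatrix}0&X_n\\X_n^t&0\end{smallmatrix}\right)$
is their model with a bipartite profile, and $X_n$ is singular exactly when this matrix has an eigenvalue at the origin. It is natural to ask whether the principle holds there too.

\begin{question}\label{q}
Is there a level of sparsity that guarantees the invertibility of $X_n$ for every profile $\Sigma_n$? How does it depend on the distribution of $\xi$?
\end{question}

\subsection{Main results: invertibility for arbitrary profiles}

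The \emph{support graph} of a matrix $\Sigma$ is the bipartite graph joining row $i$ to column $j$ when $\sigma_{ij}\ne0$. A \emph{$d$-factor} is a $d$-regular spanning subgraph. If $(\sigma_{ij}^2)$ is doubly stochastic and $d\le(\sigma_n^*)^{-2}$ is an integer, then $(d\sigma_{ij}^2)$ has entries in $[0,1]$ and line sums $d$. By the integrality of flows, the support graph then has a $d$-factor. This is the only property of the profile that we use.

\begin{theorem}[Main result]\label{th:main}
Let $\xi$ be a non-constant real random variable with $\prob(\xi=0)=0$. There is $d_0$, depending only on the law of $\xi$, with the following property. Let $d\ge d_0$, let $\Sigma$ be any real $n\times n$ matrix whose support graph has a $d$-factor, and let $W$ have iid entries distributed as $\xi$. Then
\[
\prob\big(\det(\Sigma\circ W)=0\big)\le n\exp\big(-d^{1/250}\big).
\]
In particular, in the above model, if $\prob(\xi=0)=0$ and $\sigma_n^*\log^{126}n\to0$, then almost surely $X_n$ is invertible for all large $n$.
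\end{theorem}

The theorem applies, for instance, to band matrices with $\pm1$ entries and polylogarithmic bandwidth, in any spatial dimension. It applies equally to graphs with bottlenecks or without any geometric structure. When $\xi$ has an atom at zero, the answer to Question~\ref{q} is very different.

\begin{theorem}[Entries with an atom at zero]\label{th:atom}
In the above model, suppose that $\prob(\xi=0)>0$. If $(\sigma_n^*)^{-2}\ge\sqrt n\log^{127}n$, then $X_n$ is invertible with probability tending to one.
\end{theorem}

Both results are sharp up to the power of the logarithm.

\begin{theorem}[Existence of singular profiles]\label{th:singular}
For every non-constant $\xi$ there is $c>0$ such that the following holds. Suppose that either
\begin{enumerate}
\item $\xi$ has an atom and $2\le d\le c\log n$, or
\item $\xi$ has an atom at zero and $2\le d\le c\sqrt{n/\log n}$.
\end{enumerate}
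Then there are $0/1$ matrices $A_n$, with $d$ ones in each row and column, such that $A_n\circ W_n$ is singular with probability tending to one.
\end{theorem}

If $\xi$ has no atoms, then $X_n$ is almost surely invertible for every profile, because its determinant is a non-zero polynomial in the entries. The threshold in terms of $(\sigma_n^*)^{-2}$ therefore takes one of three forms. There is none if $\xi$ has no atoms. It is polylogarithmic if $\xi$ has atoms but none at zero. It is $n^{1/2+o(1)}$ if $\xi$ has an atom at zero.

To our knowledge, earlier results on deterministic patterns require high density, expansion or a band structure. Rudelson and Zeitouni \cite{RZ} and Cook \cite{Cook18} bound the least singular value for dense, well-connected profiles. Cook's argument for signed regular digraphs \cite{Cook17} covers patterns with expansion properties. The estimates in \cite{JJLO,Tik23} concern shifted matrices and polynomial bandwidths. Closest to our question is the work of Han \cite{Han}, who proved invertibility for a class of band matrices with certain discrete entries and bandwidth $n^\beta$, $\beta>2/3$; that paper also treats symmetric band matrices.

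The difficulty with a general pattern is that a kernel vector may vanish on one part of the graph, be arithmetically structured on another, and be generic elsewhere. There are far too many such partitions for a union bound, and our proof never enumerates them. Instead, we reconstruct the kernel from most of the rows together with a short list of extra data. We then show that guessing the list costs less than the omitted rows gain, since all of them must be orthogonal to the reconstructed space.

Structured rows are replaced by relations that are cheaper to guess. This is the swapping idea of \cite{KKS,TV}, which we apply at all scales of structure simultaneously. To make sure that enough rows can be omitted, we prove a Hall-type inequality for the boundary of the support of a kernel vector (Lemma~\ref{lem:hall}).

Theorem~\ref{th:atom} combines Theorem~\ref{th:main} with a sampling theorem of Goel, Kapralov and Khanna \cite{GKK}. The graph in Theorem~\ref{th:singular}(2) follows their lower bound construction.

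The paper is organized as follows. Section~\ref{sec:inv} proves Theorems~\ref{th:main} and~\ref{th:atom}, and Section~\ref{sec:sing} proves Theorem~\ref{th:singular}. The Appendix contains the version of the swapping lemma that we need.

\section{The regime with no kernel}\label{sec:inv}

Write $X=\Sigma\circ W$. Let $G$ be the support graph of $\Sigma$ and let $G_0$ be a $d$-factor of $G$. We denote neighborhoods in these graphs by $N(\cdot)$ and $N_0(\cdot)$. For a set of rows $A$ and a set of columns $B$, let $e_0(A,B)$ be the number of edges of $G_0$ between them, let $X_{A,B}$ be the corresponding submatrix, and put $X_A=X_{A,[n]}$. We identify $\R^B$ with the vectors supported on $B$. Fix $\alpha>0$ with $\sup_a\prob(\xi=a)\le1-\alpha$.

Set $\lambda=\lceil d^{1/250}\rceil$ and
\[
q=\lambda^{12},\quad \eta=\lambda^{-10},\quad r=\lfloor d/q^3\rfloor,\quad h=\lambda^{171},\quad
\gamma=\log\frac dr,\quad w=\log\frac{\lambda^{80}}2 .
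\]
Throughout, $\lambda$ is sufficiently large in terms of the law of $\xi$. Note that $h\le\eta r$ and $\gamma=36\log\lambda+o(1)$. Theorem~\ref{th:main} is trivial if $n>e^\lambda$, so we assume $n\le e^\lambda$ and prove that
\begin{equation}\label{eq:goal}
\prob(\det X=0)\le3e^{-\lambda}.
\end{equation}
This suffices, as $n\ge d\ge3$. The last assertion of the theorem then follows from the Borel--Cantelli lemma. We will often use that a subset of $[n]$ of size at most $k$ can be chosen in at most $e^{2\lambda k}$ ways.

The support of a subspace $V\subset\R^n$ is the set of coordinates that do not vanish identically on $V$. For non-random $V$, define the \emph{level} of row $i$ by
\[
s_i(V)=-\log\prob(X_i\perp V)\in[0,\infty].
\]
If $V$ is random, $s_i(V)$ is this non-random function evaluated at $V$. A small level means that $V$ is structured on $N(i)$.

We need three lemmas. The first is the only place where the assumption $\prob(\xi=0)=0$ is used.

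\begin{lemma}\label{lem:cover}
With probability at least $1-e^{-\lambda}$, for every set of rows $A$ and set of columns $B$, the edges of $G$ between $A$ and $B$ can be covered by at most $\lambda^2\rank X_{A,B}$ vertices.
\end{lemma}

\begin{lemma}\label{lem:hall}
With probability at least $1-e^{-\lambda}$, the following holds. Let $x\in\ker X$ have support $C$, let $B,K\subset C$, let $A_1,A_2$ be disjoint sets of rows, and let $t\ge0$ be an integer. Suppose that
\begin{enumerate}
\item[(a)] $N(i)\cap C\subset K$ and $|N_0(i)\cap C|\le d/q^2$ for every $i\in A_1$;
\item[(b)] $|K|\le t$ and $e_0(A_2,B)\le dt/q$.
\end{enumerate}
Then $|A_1|+|A_2|+|B|-n\le\eta t$.
\end{lemma}

A \emph{block} is a pair $(i,J)$ with $J\subset N_0(i)$ and $|J|=r$.

\begin{lemma}\label{lem:swap}
For every block $(i,J)$ there is a probability measure $\nu_{i,J}$, on a countable set of $(r-h)$-tuples of vectors in $\R^J$, with the following property. Let $V$ be any subspace with $J\subset\supp V$ and $s_i(V)\le\lambda^{10}$. Then the tuples that are linearly independent and orthogonal to $V$ have total mass at least
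\[
\exp\big(-(r-h)(s_i(V)-w)\big).
\]
In particular, $s_i(V)\ge w$.
\end{lemma}

We first deduce the theorem. Lemmas~\ref{lem:cover} and~\ref{lem:hall} are proved afterwards, and Lemma~\ref{lem:swap} in the Appendix.

\begin{proof}[Proof of Theorem~\ref{th:main}]
\emph{Step 1: a weighted union bound.} A \emph{code} $\omega$ consists of the following non-random data:
\begin{itemize}
\item a possibly empty sequence of blocks $(i_a,J_a)$ with disjoint sets $J_a$, whose union we denote by $D$;
\item for each $a$, a tuple $\mathbf y_a$ with $\nu_{i_a,J_a}(\mathbf y_a)>0$; we write $\mathcal R$ for the collection of all vectors in these tuples;
\item a set $\Omega_1$ of rows, each having at least $r$ neighbors in $D$ in the graph $G_0$;
\item a set of rows $\Omega_2$, and two sets of columns $L$ and $Z$.
\end{itemize}
Put $\Omega=\Omega_1\cup\Omega_2$. To the code we associate the random subspace
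\[
V_\omega=\Big\{v\in\R^n:\ X_{\Omega^c}v=0,\ \ v\perp\mathcal R,\ \ v=0\text{ on }Z\cup\big(N(\Omega_1)\setminus(D\cup L)\big)\Big\}
\]
and the weight
\[
\pi(\omega)=\exp\Big(-(\gamma+3)|D|-\gamma|\Omega_1|-\lambda\big(|\Omega_2|+|L|+|Z|\big)\Big)\prod_a\nu_{i_a,J_a}(\mathbf y_a).
\]

There are at most $n\binom dr\le\frac12e^{(\gamma+2)r}$ blocks, so the sum of $e^{-(\gamma+2)|D|}$ over all sequences of blocks is at most $2$. Given $D$, at most $d|D|/r=e^\gamma|D|$ rows are eligible for $\Omega_1$, so $\sum_{\Omega_1}e^{-\gamma|\Omega_1|}\le e^{|D|}$. Each of $\Omega_2,L,Z$ contributes a factor $(1+e^{-\lambda})^n\le e$. Hence $\sum_\omega\pi(\omega)\le2e^3$. Define
\[
\Xi=\sum_\omega\pi(\omega)\,\mathbf 1_{\{X_\Omega V_\omega=0\}}\exp\Big(\sum_{i\in\Omega}\min\big(s_i(V_\omega),\lambda^{10}\big)\Big).
\]
The space $V_\omega$ is independent of the rows in $\Omega$, so each summand has expectation at most $\pi(\omega)$. By Markov's inequality, $\prob(\Xi\ge e^{2\lambda})\le e^{-\lambda}$.

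Now fix a realization of $X$ for which the conclusions of Lemmas~\ref{lem:cover} and~\ref{lem:hall} hold and $V:=\ker X\ne\{0\}$. To prove \eqref{eq:goal}, it suffices to show that $\Xi\ge e^{2\lambda}$.

\medskip
\emph{Step 2: blocks and the choice of a level.} Let $C=\supp V$ and $s_i=s_i(V)$. Some vector of $V$ has support exactly $C$. Call row $i$ \emph{dense} if $|N_0(i)\cap C|>d/q^2$, and \emph{sparse} otherwise. By Lemma~\ref{lem:swap}, every dense row has $s_i\ge w\ge\gamma$. Let $T_s$ and $U_s$ be the sets of dense rows with $s_i\le s$ and $s_i>s$, respectively.

Go through the dense rows of level at most $\lambda^{10}$ in non-decreasing order of level. As long as the current row $i$ has at least $r$ unused columns in $N_0(i)\cap C$, form a block $(i,J)$ from $r$ of them and mark these as used. For $s\le\lambda^{10}$, let $D_s$ be the set of columns used by rows of level at most $s$.

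In $G_0$, a row of $T_s$ has fewer than $r$ neighbors in $C\setminus D_s$, and therefore at least $d/(2q^2)\ge r$ neighbors in $D_s$. It follows that $|T_s|\le2q^2|D_s|$ and
\begin{equation}\label{eq:leak}
e_0(T_s,C\setminus D_s)\le r|T_s|\le2d|D_s|/q .
\end{equation}

Put $\Delta=\lambda^4$. We claim that there is $s^*\in[2\Delta,\lambda^{10}]$ with
\begin{equation}\label{eq:slow}
|D_{s^*}\setminus D_{s^*-\Delta}|\le|D_{s^*}|/\Delta .
\end{equation}
Otherwise $D_{2\Delta}\ne\emptyset$ and $|D_{k\Delta}|\ge e^{1/\Delta}|D_{(k-1)\Delta}|$ for $3\le k\le\lambda^6$, which gives $|D_{\lambda^{10}}|>e^\lambda\ge n$. Write $T,U,D$ for $T_{s^*},U_{s^*},D_{s^*}$, and keep only the blocks $(i_a,J_a)$ that make up $D$.

By Lemma~\ref{lem:cover}, there are a set of rows $F\subset U^c$ and a set of columns $L\subset C\setminus D$ that cover all edges of $G$ between $U^c$ and $C\setminus D$, with
\begin{equation}\label{eq:tau}
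\tau:=|F|+|L|\le\lambda^2\rank X_{U^c,C\setminus D}.
\end{equation}
In particular,
\begin{equation}\label{eq:nbrs}
N(i)\cap C\subset D\cup L\qquad\text{for all }i\notin U\cup F.
\end{equation}

For $s\le s^*$, apply Lemma~\ref{lem:hall} with $B=C\setminus D_s$, $K=D\cup L$ and $t=2|D|+\tau$. Take $A_1$ to be the sparse rows outside $F$, and $A_2$ to be $T_s$ together with the sparse rows in $F$. Condition (a) follows from \eqref{eq:nbrs}. Condition (b) follows from \eqref{eq:leak}, since the sparse rows in $F$ contribute at most $d|F|/q^2$ edges. As $A_1\cup A_2=U_s^c$, we obtain
\begin{equation}\label{eq:hall}
|C\setminus D_s|-|U_s|\le\eta(2|D|+\tau),\qquad 0\le s\le s^*.
\end{equation}

\medskip
\emph{Step 3: the omitted rows.} Call a choice of tuples $(\mathbf y_a)$ \emph{admissible} if each $\mathbf y_a$ is linearly independent, is orthogonal to $V$, and has positive mass. Fix an admissible choice, with collection of vectors $\mathcal R$. The subspace of $\R^D$ orthogonal to $\mathcal R$ has dimension
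\[
\phi:=h|D|/r\le\eta|D|.
\]

Start with the space of vectors in $\R^C$ that are orthogonal to $\mathcal R$ and to all sparse rows. Go through the dense rows in non-decreasing order of level. If the current row is orthogonal to the current space, \emph{omit} it. Otherwise, intersect the space with the orthogonal complement of that row. The final space is $V$. Thus, if $\Omega$ denotes the set of omitted rows,
\begin{equation}\label{eq:recover}
\{v\in\R^C:\ v\perp\mathcal R,\ X_{\Omega^c}v=0\}=V.
\end{equation}

After the rows of $T_s$ have been processed, the current space is
\[
E_s=\{v\in\R^C:\ v\perp\mathcal R,\ X_{U_s^c}v=0\}.
\]
The projection of $E_s$ onto $\R^D$ has dimension at most $\phi$, and its kernel is $\ker X_{U_s^c,C\setminus D}$. Therefore
\[
\dim E_s\le\phi+|C\setminus D|-\rank X_{U_s^c,C\setminus D}.
\]
Exactly $\dim E_s-\dim V$ rows of $U_s$ are not omitted. Using \eqref{eq:hall} and $\dim V\ge1$, we get for $s\le s^*$
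\begin{equation}\label{eq:omit}
|\Omega\cap U_s|\ge1+|D\setminus D_s|+\rank X_{U_s^c,C\setminus D}-\eta(3|D|+\tau).
\end{equation}
Set $u=|\Omega\cap U|$. At $s=s^*$, inequalities \eqref{eq:omit} and \eqref{eq:tau} give $u+3\eta|D|\ge1+\tau/(2\lambda^2)$. Consequently,
\begin{equation}\label{eq:u}
\lambda\tau\le2\lambda^3u+|D|,\qquad\text{and}\qquad u\ge1\ \text{ if }D=\emptyset.
\end{equation}

\medskip
\emph{Step 4: a code for the kernel.} Let $\Omega_1=(\Omega\cap T)\setminus F$ and $\Omega_2=\Omega\setminus\Omega_1$. The rows of $\Omega_1$ are eligible by Step 2, and $|\Omega_2|+|L|\le u+\tau$. Let $V'$ be the space $V_\omega$ associated with these data and $Z=\emptyset$. By \eqref{eq:nbrs}, we have $V\subset V'$, and so $V=\{v\in V':X_\Omega v=0\}$.

For $v\in V'$, the vector $X_{\Omega_1}v$ depends only on the restriction of $v$ to $D\cup L$. This restriction ranges over a space of dimension at most $\phi+|L|$. Hence
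\[
\dim V'-\dim V\le\phi+|L|+|\Omega_2|\le\phi+u+\tau .
\]
On the other hand, $V'\cap\R^C=V$ by \eqref{eq:recover}. So there is a set $Z\subset C^c$ with $|Z|\le\phi+u+\tau$ such that the vectors of $V'$ vanishing on $Z$ are exactly those of $V$. We have thus attached to every admissible choice a code $\omega$ with $V_\omega=V$, and different choices give different codes.

\medskip
\emph{Step 5: the weight of these codes.} By Lemma~\ref{lem:swap}, the admissible choices have total mass at least $\exp\big(-(r-h)\sum_a(s_{i_a}-w)\big)$. Therefore $\log\Xi$ is at least the infimum, over admissible choices, of
\[
\Gamma=\sum_{i\in\Omega}\big(\min(s_i,s^*)-\gamma\big)-(r-h)\sum_a(s_{i_a}-w)-(\gamma+3)|D|-\lambda(2u+2\tau+\phi).
\]
All levels of dense rows are at least $\gamma$, so
\[
\sum_{i\in\Omega}\big(\min(s_i,s^*)-\gamma\big)=\int_\gamma^{s^*}|\Omega\cap U_s|\,ds
\]
and
\[
(r-h)\sum_a(s_{i_a}-w)\le\int_\gamma^{s^*}|D\setminus D_s|\,ds-(1-\eta)(w-\gamma)|D|.
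\]
By \eqref{eq:omit}, the difference $|\Omega\cap U_s|-|D\setminus D_s|$ is always at least $-\eta(3|D|+\tau)$. By \eqref{eq:slow}, it is at least $u-|D|/\Delta$ on $[s^*-\Delta,s^*]$. Since $\eta s^*\le1$,
\[
\int_\gamma^{s^*}\big(|\Omega\cap U_s|-|D\setminus D_s|\big)\,ds\ge\Delta u-4|D|-\tau.
\]
Combining these bounds with $\lambda\phi\le|D|$ and \eqref{eq:u}, we find
\begin{align*}
\Gamma&\ge(\lambda^4-2\lambda)u-3\lambda\tau+\big((1-\eta)(w-\gamma)-\gamma-8\big)|D|\\
&\ge(\lambda^4-6\lambda^3-2\lambda)u+\big((1-\eta)(w-\gamma)-\gamma-11\big)|D|\ \ge\ \tfrac12\lambda^4u+|D|.
\end{align*}
In the last step we used $w-2\gamma=8\log\lambda+O(1)$. By \eqref{eq:u}, either $u\ge1$ or $|D|\ge r$. In both cases $\Gamma\ge2\lambda$, which completes the proof.
\end{proof}

The proof of Lemma~\ref{lem:cover} uses the known fact that a matrix of low rank with a non-zero diagonal cannot be sparse; compare \cite{GRW}.

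\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Almost surely, the entries of $X$ on the edges of $G$ are non-zero. Suppose that the conclusion fails. By K\H onig's theorem, $G$ then has a matching of some size $k$ whose endpoints span a $k\times k$ submatrix of rank $\varrho$, where $1\le\varrho<k/\lambda^2$. Choose an invertible $\varrho\times\varrho$ submatrix $X_{I,P}$ of it, and discard the matching edges that meet $I$ or $P$. There remain $k'\ge k/2$ edges, with sets of endpoints $A'$ and $B'$. Let $m$ be the number of edges of $G$ between $A'$ and $B'$.

By Tur\'an's theorem, the remaining matching contains an induced matching of size at least $(k')^2/(2m)$. This gives an invertible diagonal submatrix. Hence $\varrho\ge k^2/(8m)$, and so $m\ge\lambda^2k/8$. On the other hand,
\[
X_{A',B'}=X_{A',P}\,X_{I,P}^{-1}\,X_{I,B'}.
\]
For fixed $I,P,A',B'$, the right-hand side is independent of $X_{A',B'}$, so this identity has probability at most $(1-\alpha)^m$. The failure probability is thus at most $\sum_{k\ge1}e^{8\lambda k-\alpha\lambda^2k/8}\le e^{-\lambda}$.
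\end{proof}

For Lemma~\ref{lem:hall}, we show that a violation produces many rows that can be located from little information and that annihilate a vector on a small set of columns.

\begin{proof}[Proof of Lemma~\ref{lem:hall}]
Fix a decomposition of $G_0$ into $d$ perfect matchings, viewed as bijections from rows to columns. For a set $Q$ of $q$ of these matchings, let $G_Q$ be their union, with neighborhoods $N_Q(\cdot)$.

Suppose that the hypotheses hold, put $A=A_1\cup A_2$, and assume that
\[
m:=|A|+|B|-n>\eta t .
\]
We have $e_0(A_1,B)\le d|K|\le dt$, so $e_0(A,B)\le2dt$. Some matching $M$ of the decomposition therefore has at most $2t$ edges between $A$ and $B$. Let
\[
I=\{i\in A:M(i)\in B\},\qquad J=\{j\notin B:M^{-1}(j)\notin A\}.
\]
Then $|I|-|J|=m>0$. Thus $|J|<|I|\le2t$, and in particular $t\ge1$.

Choose $Q$ uniformly at random. Let $Y_1$ be the number of edges of $G_Q$ between $A_2$ and $B$. Let $Y_2$ be the number of pairs of edges of $G_Q$ between $A_1$ and $B$ that share a row. By (a) and (b),
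\[
\esp_QY_1\le t,\qquad\esp_QY_2\le dt\cdot\frac d{q^2}\cdot\Big(\frac qd\Big)^2=t.
\]
So $Y_1+Y_2\le4t$ for at least half of the sets $Q$. Fix such a set, and define
\[
H=N_Q(A)\cap B,\qquad E=\{i\in A_2:N_Q(i)\cap B\ne\emptyset\}.
\]
Then $|H|\le|K|+Y_1\le5t$ and $|E|\le4t$.

Let $\bar A$ be the smallest set of rows that contains $I$ and satisfies
\[
i\in\bar A,\quad j\in N_Q(i)\setminus(H\cup J)\quad\Longrightarrow\quad M^{-1}(j)\in\bar A.
\]
If $i\in A$ and $j\in N_Q(i)\setminus(H\cup J)$, then $j\notin B$, and hence $M^{-1}(j)\in A\setminus I$. It follows that $\bar A\subset A$ and
\[
N_Q(\bar A)\setminus H\subset J\cup M(\bar A\setminus I).
\]
The set on the right has at most $|\bar A|-m$ elements. Since $G_Q$ is $q$-regular, it has at least $qm$ edges between $\bar A$ and $H$. Put
\[
S=\{i\in\bar A\setminus E:N_Q(i)\cap H\ne\emptyset\}.
\]
This set is determined by $Q,M,I,J,H,E$. It is contained in $A_1$, and
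\[
|S|\ge qm-Y_1-Y_2\ge(\lambda^2-4)t.
\]
By (a), every row of $S$ has a neighbor in $K$, and $X_{S,K}x_K=0$. The vector $x_K$ has no zero coordinates. Let $S_0\subset S$ index a basis of the row space of $X_{S,K}$, so that $|S_0|\le t$.

For a given $Q$, call $(t,M,I,J,H,E,K,S_0)$ a \emph{witness} if the following hold:
\begin{itemize}
\item $t\ge1$ and the sets satisfy the above size bounds;
\item the resulting set $S$ contains $S_0$ and has at least $(\lambda^2-4)t$ rows, each with a neighbor in $K$;
\item $\ker X_{S_0,K}$ contains a vector with no zero coordinates, and equals $\ker X_{S,K}$.
\end{itemize}
Only the last condition is random. Condition on the rows in $S_0$ and fix such a vector. Each row of $S\setminus S_0$ is orthogonal to it with probability at most $1-\alpha$, independently of the others. For each $t$ there are at most $d\,e^{30\lambda t}\le e^{31\lambda t}$ candidates. So, for fixed $Q$, a witness exists with probability at most
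\[
\sum_{t\ge1}e^{31\lambda t-\alpha(\lambda^2-5)t}\le\tfrac12e^{-\lambda}.
\]
We showed that if the conclusion of the lemma fails, then at least half of the sets $Q$ have a witness. By Markov's inequality, this has probability at most $e^{-\lambda}$.
\end{proof}

For Theorem~\ref{th:atom} we use the sampling theorem of \cite{GKK}. It states that there is an absolute constant $C_0$ with the following property. If the edges of a $d$-regular bipartite graph with $n+n$ vertices are kept independently with probability at least $C_0n\log n/d^2$, then the resulting graph has a perfect matching with probability $1-o(1)$.

\begin{proof}[Proof of Theorem~\ref{th:atom}]
Let $p=\prob(\xi=0)$, $d=\lfloor(\sigma_n^*)^{-2}\rfloor$ and $k=\lceil\log^{251}n\rceil$. Give the edges of a $d$-factor of $\Sigma_n$ independent uniform labels from $[2k]$. The edges that have a given label and carry a non-zero entry of $W_n$ form a sample of rate $(1-p)/(2k)$. For large $n$ this rate is at least $C_0n\log n/d^2$, so each of the $2k$ samples has a perfect matching with probability $1-o(1)$. By Markov's inequality, with probability $1-o(1)$ at least $k$ of them do. The samples are edge-disjoint, so in that case the support graph of $X_n$ has a $k$-factor.

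Condition on the positions of the zeros of $W_n$. The other entries are iid with the law of $\xi$ given $\xi\ne0$, which is non-constant because $\xi$ is centered. By Theorem~\ref{th:main}, whenever the $k$-factor exists, the conditional probability of singularity is at most $n\exp(-k^{1/250})=o(1)$.
\end{proof}

\begin{remark}
We have not optimized the exponent $1/250$. We expect the bound $ne^{-cd}$ in Theorem~\ref{th:main}, which would give the threshold $\log n$, as for outliers in \cite{ASTY}. Our argument does not reach this bound. It also uses the independence of the rows, so among symmetric matrices it covers only bipartite profiles. The general symmetric case is left open.
\end{remark}

\section{Singularity in the subcritical regime}\label{sec:sing}

We prove Theorem~\ref{th:singular}. It suffices to construct a suitable $d$-regular pattern of size at most $n-d$. The remaining rows and columns can then be filled with any $d$-regular diagonal block, for example a circulant one.

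\medskip
(1) Let $\xi$ have an atom of mass $p\in(0,1)$, and assume $d\le\log n/(4\log(1/p))$. Take $\lfloor n/d\rfloor-1$ diagonal $d\times d$ blocks of ones. In each block, the first two rows of the random matrix coincide with probability at least $p^{2d}\ge n^{-1/2}$. The blocks are independent, so one of them is singular with probability tending to one.

\medskip
(2) Let $p=\prob(\xi=0)$ and $\ell=\lceil2p^{-1}\log n\rceil$. A \emph{cell} is the graph $K_{d,d}$ with one edge removed. We call the row of the missing edge the entrance of the cell, and its column the exit.

Take an extra column $j_0$, an extra row $i_0$, and $d$ chains of $\ell$ cells each. In every chain, join $j_0$ to the first entrance, each exit to the next entrance, and the last exit to $i_0$. Call these edges \emph{links}. The resulting graph is $d$-regular and has $d^2\ell+1$ rows, which is at most $n-d$ if $c$ is small enough.

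With probability at least $1-d(1-p)^\ell\ge1-1/n$, every chain contains a link on which the entry of $W_n$ is zero. On this event, let $B$ consist of $j_0$ and, from every chain, the columns of the cells that precede its first zero link. All non-zero entries in these columns lie in the rows of the same cells. There are only $|B|-1$ such rows, so the columns in $B$ are linearly dependent. \qed

\appendix
\section{The swapping lemma}

We prove Lemma~\ref{lem:swap}. The argument follows the Fourier comparison with a lazy random vector from \cite{KKS,TV}, which goes back to Hal\'asz \cite{Hal}, together with an observation of Odlyzko \cite{Odl}. We use Kneser's inequality \cite{Kne}: if $P_1,P_2$ are non-empty compact subsets of a compact connected abelian group with Haar probability measure $|\cdot|$, then
\[
|P_1+P_2|\ge\min(1,|P_1|+|P_2|).
\]

Fix a block $(i,J)$ and a subspace $V$ as in the lemma, and write $s=s_i(V)\le\lambda^{10}$. For $j\in J$, let $v_j\in V^*$ be the non-zero functional $x\mapsto\sigma_{ij}x_j$. Let $\xi_j,\xi_j'$ be independent copies of $\xi$. Conditioning on the entries outside $J$ gives
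\begin{equation}\label{eq:atom}
e^{-s}\le\sup_{a\in V^*}\prob\Big(\sum_{j\in J}\xi_jv_j=a\Big).
\end{equation}
If the law of $\xi$ has a non-atomic part of mass $\beta>0$, the right-hand side is at most $(1-\beta)^r<e^{-\lambda^{10}}$. In that case no such $V$ exists and there is nothing to prove. We therefore assume that $\xi$ is purely atomic.

Put $k=\lambda^{80}$ and $p=1/(4k^2)$. Let $Y\in\R^J$ have coordinates
\[
Y_j=\delta_j\sigma_{ij}(\xi_j-\xi_j'),
\]
where the $\delta_j$ are independent Bernoulli variables of mean $p$, independent of the rest. Let $\nu_{i,J}$ be the law of $r-h$ independent copies of $Y$. It does not depend on $V$.

The vectors $av_j$, where $a$ is an atom of $\xi$ and $j\in J$, generate a countable torsion-free group. Its character group is compact and connected. For a character $\theta$, set
\[
\psi_j(\theta)=1-|\esp\theta(\xi_jv_j)|^2=\tfrac12\esp\big|1-\theta\big((\xi_j-\xi_j')v_j\big)\big|^2,\qquad\Psi=\sum_{j\in J}\psi_j .
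\]
Fourier inversion and \eqref{eq:atom} give
\begin{equation}\label{eq:fourier}
e^{-s}\le\int e^{-\Psi/2}\,d\theta,\qquad
\prob(Y\perp V)=\int\prod_{j\in J}(1-p\psi_j)\,d\theta\ge\int e^{-\Psi/(2k^2)}\,d\theta .
\end{equation}

Consider the compact sets $P(z)=\{\Psi\le z\}$ for $z\ge0$. The function $\sqrt\Psi$ is subadditive, so the $k$-fold sumset of $P(z)$ lies in $P(k^2z)$. Moreover, $\int\Psi\,d\theta=r\,\prob(\xi_j\ne\xi_j')\ge\alpha r$, so $|P(z)|<1$ for $z<\alpha r$. Kneser's inequality then yields
\[
|P(z)|\le|P(k^2z)|/k\qquad\text{whenever }k^2z<\alpha r.
\]
It follows that
\[
\int e^{-\Psi/2}\,d\theta=\int_0^\infty|P(2z)|e^{-z}\,dz\le\frac1k\int e^{-\Psi/(2k^2)}\,d\theta+e^{-\alpha r/(2k^2)}.
\]
Since $r\ge h$ and $\alpha ph=\alpha\lambda^{11}/4$, we have $e^{-\alpha r/(2k^2)}\le e^{-\alpha ph}\le e^{-s}/4$. Together with \eqref{eq:fourier}, this gives
\[
\prob(Y\perp V)\ge\tfrac34ke^{-s}.
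\]

Finally, let $E\subset\R^J$ be a subspace of codimension at least $h$. On $E$, some $h$ coordinates are determined by the others. Every atom of $Y_j$ has mass at most $1-\alpha p$, so $\prob(Y\in E)\le e^{-\alpha ph}\le e^{-s}/4$. Therefore
\[
\prob(Y\perp V,\ Y\notin E)\ge\tfrac12ke^{-s}=e^{w-s}.
\]
Applying this successively to the $r-h$ copies of $Y$, with $E$ the span of the earlier copies, proves the lemma. \qed

\end{document}
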